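\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,vmargin={3.2cm,3.2cm},hmargin={2.5cm,2.5cm}]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sT}{\mathsf{T}}
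\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}

\title{\textsc{Branching Markov additive processes\\ with a continuum of types:\\ sharp asymptotics of an accelerating front}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study branching Brownian motions whose diffusivity is an unbounded, regularly varying function of a heritable type, the type being itself a reflected Brownian motion. When the diffusivity equals the type, this is the local cane toads model, whose front is known to accelerate like $\frac43t^{3/2}$.

We locate the front with an error that vanishes on the scale of its width. The extremal process converges to an explicit randomly shifted decorated Poisson process. The solutions of the associated FKPP equation converge, near the tip of the front, to the minimal one-dimensional travelling wave. In the cane toads model the front lies at $\frac43t^{3/2}-\kappa\sqrt t\log t+O(\sqrt t)$, with $\kappa=\frac32$ for the rightmost particle, $\kappa=2$ for front-like initial data, and $\kappa=\frac52$ for compactly supported data.
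\end{abstract}

\section{Introduction}

\subsection{A motivating model: the cane toads equation}
Consider a population in which motility is inherited and subject to mutation. With local competition, its density solves
\begin{equation}\label{eq:toads}
\partial_tu=\theta\,\partial_x^2u+\partial_\theta^2u+u(1-u),\qquad x\in\RR,\ \theta>\theta_0>0,
\end{equation}
with a Neumann condition at $\theta_0$. Equations of this kind were proposed in \cite{BCMV,Betal} to explain why the invasion of Australia by cane toads is speeding up. Berestycki, Mouhot and Raoul \cite{BMR} and Bouin, Henderson and Ryzhik \cite{BHR1} proved that the front of \eqref{eq:toads} lies at $(\frac43+o(1))t^{3/2}$.

Equation \eqref{eq:toads} is the FKPP equation of a branching Brownian motion (BBM) with type-dependent motion. For finitely many types, Liang, Ren, Shi and Yang \cite{LRSY} treat such systems as branching Markov additive processes (MAPs), and obtain their martingales, speed and travelling waves. In \cite[Section 1.6]{LRSY} they ask for the fine behaviour of the extremal particles and of the FKPP front, and for a theory with infinitely many types. The cane toads model combines the two problems. It also lies beyond the reach of Perron--Frobenius theory: the Laplace transform $\EE[e^{pX_t}]$ of the motion grows at least like $e^{p^4t^3/3}$, so there is no principal eigenvalue and no critical parameter. The following questions arise.
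\begin{itemize}
\item What replaces Bramson's logarithmic correction when the front accelerates?
\item Do the extremal particles have a limit law, and which martingale shifts it?
\item Does the solution of \eqref{eq:toads} approach a definite profile?
\end{itemize}
We answer these questions for every smoothly varying diffusivity of positive index.

\subsection{Variable motility viewed as a branching MAP}
A particle has a position $X\in\RR$ and a type $Y\in[0,\infty)$. Given a function $A\colon[0,\infty)\to(0,\infty)$, particles evolve independently as follows.
\begin{itemize}
\item (Movement) The position solves $\dd X=\sqrt{2A(Y)}\,\dd W$, where $W$ is a standard Brownian motion.
\item (Change of type) The type is a Brownian motion with generator $\partial_y^2$, reflected at $0$ and independent of $W$.
\item (Branching) At rate $\beta$ a particle is replaced by children with the same position and type. Their number has a law $\mu$ on $\{1,2,\dots\}$ with mean $m>1$ and finite variance. We normalise $\beta(m-1)=1$.
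\end{itemize}
Along a line of descent, $(X,Y)$ is a MAP modulated by a null recurrent diffusion. The process starts from one particle at an arbitrary fixed point, and its law is denoted by $\bP$. We write $\cN_t$ for the set of particles alive at time $t$. Our standing assumption is:
\begin{enumerate}[label=(A),leftmargin=4em]
\item $A$ is smooth, and there is $\alpha>0$ such that, for every $n\ge1$,
\[
y^nA^{(n)}(y)/A(y)\longrightarrow\alpha(\alpha-1)\cdots(\alpha-n+1)\qquad\text{as }y\to\infty .
\]
\end{enumerate}
This is smooth variation of index $\alpha$ in the sense of \cite{BGT}. Two constants will appear throughout:
\[
k=\int_0^1\frac{\dd u}{\sqrt{1-u^\alpha}},\qquad \sigma^2=\frac4{\alpha k^2}.
\]

The motion is associated with the metric $\dd x^2/A(y)+\dd y^2$. For large $h$, consider the geodesic from the origin that becomes horizontal at height $h$. Its length up to this apex, and the abscissa of the apex, are
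\begin{equation}\label{eq:Rb}
R(h)=\int_0^h\frac{\sqrt{A(h)}\,\dd y}{\sqrt{A(h)-A(y)}},\qquad b(h)=\int_0^h\frac{A(y)\,\dd y}{\sqrt{A(h)-A(y)}}.
\end{equation}
The function $R$ is continuous and $R(h)\sim kh$. For large $r$, let $\fh(r)$ be the largest solution of $R(h)=r$, and set $\fb(r)=b(\fh(r))$.

\subsection{Main results}
By symmetry we may work with the rightmost particle. We first recall the single-type theory. A \emph{standard BBM} $(B_v)$ moves with generator $\partial_y^2$ and branches as above. Its derivative martingale $\sum_{v\in\cN_s}(2s-B_v(s))e^{B_v(s)-2s}$ has an almost sure limit $Z^+\in(0,\infty)$. When the BBM starts from $0$,
\begin{equation}\label{eq:tail}
1-\bE[e^{-\lambda Z^+}]\sim\lambda\log(1/\lambda)\qquad\text{as }\lambda\downarrow0;
\end{equation}
see \cite{LS,Kyp}. By \cite{Bra,LS,ABBS,ABK}, there are a constant $C_*>0$ and a law $\mathcal D$ on point measures with maximum $0$ such that
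\begin{equation}\label{eq:BBM}
\sum_{v\in\cN_t}\delta_{B_v(t)-2t+\frac32\log t}\ \Longrightarrow\ \cE(C_*Z^+).
\end{equation}
Here $\cE(\lambda)$ is, given $\lambda$, a Poisson process of intensity $\lambda e^{-x}\dd x$ whose atoms are decorated by independent copies of $\mathcal D$. It has no multiple points. Convergence of point processes is tested against bounded continuous functions that vanish on a left half-line, so it includes convergence of the maximum.

In our model the types alone form a reflected standard BBM, and
\[
Z=\lim_{s\to\infty}\sum_{v\in\cN_s}(2s-Y_v(s))\,e^{Y_v(s)-2s}
\]
exists in $(0,\infty)$ almost surely (Lemma~\ref{lem:twosided}).

\begin{theorem}[Extremal process]\label{thm:ext}
Assume \textup{(A)}. Let $r_t=2t-\frac32\log t$, $h_t=\fh(r_t)$ and $b_t=\fb(r_t)$. Then, jointly with $Z$,
\[
\sum_{v\in\cN_t}\delta_{(X_v(t)-b_t)/\sqrt{A(h_t)}}\ \Longrightarrow\ \cE\big(C_*Z/\sqrt k\big).
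\]
In particular, $M_t=\max_{v\in\cN_t}X_v(t)$ satisfies
\[
\lim_{t\to\infty}\bP\big(M_t\le b_t+x\sqrt{A(h_t)}\big)=\bE\Big[\exp\big(-C_*k^{-1/2}Ze^{-x}\big)\Big],\qquad x\in\RR.
\]
If $Y_t^*$ is the type of the rightmost particle, then $(Y^*_t-h_t)/\sqrt t$ converges, jointly with the above, to an independent centred Gaussian variable of variance $\sigma^2$.
\end{theorem}

Thus the extremal \emph{positions} are shifted by the derivative martingale of the \emph{types}, and the decoration is that of standard BBM whatever $A$ is.

We turn to the FKPP equation
\begin{equation}\label{eq:FKPP}
\partial_tu=A(y)\,\partial_x^2u+\partial_y^2u+f(u),\qquad \partial_yu|_{y=0}=0,\qquad u(0,\cdot)=u_0 .
\end{equation}
We assume that $f\in C^2[0,1]$ vanishes at $0$ and $1$, is positive in between, and satisfies $f'\le f'(0)=1$. This includes the nonlinearity $\beta(1-u-\sum_n\mu(n)(1-u)^n)$ of the particle system, but $f$ need not come from a branching law. Let $U$ be the minimal travelling wave in one dimension:
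\[
U''+2U'+f(U)=0,\qquad U(-\infty)=1,\qquad U(x)\sim xe^{-x}\ \text{ as }x\to\infty .
\]
It is strictly decreasing, and $|U'(x)|\le C(1+x_+)e^{-x}$. The datum $u_0$ is measurable with values in $[0,1]$, and vanishes outside $(-\infty,K_0]\times[0,K_0]$ for some $K_0$. We consider two classes.
\begin{enumerate}[leftmargin=4em]
\item[(C)] $u_0$ has compact support and is not a.e.\ zero. Set $r_t=2t-2\log t-\frac12\log A(t)$.
\item[(F)] $u_0(x,y)\to g(y)$ as $x\to-\infty$, where $g$ is not a.e.\ zero. Set $r_t=2t-2\log t$.
\end{enumerate}

\begin{theorem}[Convergence to the travelling wave]\label{thm:FKPP}
Assume \textup{(A)}, and either \textup{(C)} or \textup{(F)}. Let $h_t=\fh(r_t)$ and $b_t=\fb(r_t)$. There is $x_\infty\in\RR$ such that, locally uniformly in $(x,y)\in\RR^2$,
\[
\lim_{t\to\infty}u\big(t,\ b_t+x\sqrt{A(h_t)},\ h_t+y\sqrt t\big)=U\Big(x-x_\infty+\frac{y^2}{2\sigma^2}\Big).
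\]
For every $\lambda\in(0,1)$, the front position $X_\lambda(t)=\sup\{x: u(t,x,y)\ge\lambda\text{ for some }y\}$ satisfies
\[
X_\lambda(t)=b_t+\big(x_\infty+U^{-1}(\lambda)+o(1)\big)\sqrt{A(h_t)} .
\]
\end{theorem}

Both proofs use the distance to the vertical line $x=b_t$ as a coordinate. Its gradient has length one. By L\'evy's characterisation, its martingale parts along the lines of descent therefore form \emph{exactly} a standard BBM. What remains is a drift, whose integral along every relevant path is close to one deterministic constant. This gives Theorem~\ref{thm:ext}. In Theorem~\ref{thm:FKPP} the solution also spreads across the geodesic over a distance $\sqrt t$, which costs a further $\frac12\log t$. A compactly supported datum is narrower than the front by a factor of order $\sqrt{A(t)}$, which accounts for the last term of $r_t$.

\subsection{Related works}
With finitely many types the front moves linearly. Besides \cite{LRSY}, we refer to \cite{HRS} for the extremal process of irreducible multitype BBM, and to \cite{Big,BM,MR,Sta} for reducible systems. Belloum and Mallein \cite{BM} describe their two-type process as a toy model for the cane toads. Harris and Williams \cite{HW} studied a continuum of types following an ergodic diffusion, where the speed is again finite. When the motility is bounded, Bouin, Henderson and Ryzhik \cite{BHR2} proved Bramson's delay for the cane toads equation, up to a bounded error.

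For unbounded motility, the closest works are \cite{BMR,BHR1} and the paper of Henderson, Perthame and Souganidis \cite{HPS}, which allows general diffusivities and describes the front through a Hamilton--Jacobi equation. They determine the leading order, and the role of geodesics at that order comes from them and from Freidlin \cite{Fre}. To our knowledge, no lower-order term, limit law or limiting profile was known for these accelerating fronts.

Several ingredients of our proofs have antecedents. Treating a distance as a one-dimensional coordinate with a curvature drift goes back to G\"artner \cite{Gar} in Euclidean space, and underlies the work on multidimensional BBM in \cite{Mal1,BKLMZ}. Matching a diffusive zone to a travelling wave is the scheme of \cite{HNRR,NRR}. Conditioning on a fixed large time is due to Lalley and Sellke \cite{LS}.

\subsection{Examples: power-law diffusivities}
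Let $A(y)=\theta^\alpha$ with $\theta=\theta_0+y$. Writing $H=\theta_0+h$, we find from \eqref{eq:Rb} that $R(h)=kH-\theta_0+o(1)$ and $b(h)=\frac{2k}{2+\alpha}H^{1+\alpha/2}+o(1)$. Hence
\[
\fb\big(2t-\kappa\log t+o(1)\big)=\Big(\frac{2t}k\Big)^{\alpha/2}\Big(\frac{4t}{2+\alpha}-\kappa\log t+\theta_0+o(1)\Big).
\]
The coefficient $\kappa$ equals $\frac32$ for the rightmost particle, $2$ in case (F), and $2+\frac\alpha2$ in case (C).

\paragraph{A connection with \cite{BMR,BHR1}}
For $\alpha=1$ we have $k=2$ and $\sigma=1$, and the two theorems read as follows.

\begin{corollary}[Cane toads]
Let $A(y)=\theta_0+y$, and let $G$ be a standard Gumbel variable independent of $Z$. Then
\[
\frac{M_t-\frac43t^{3/2}+\frac32\sqrt t\log t}{\sqrt t}\ \Longrightarrow\ G+\theta_0+\log\frac{C_*Z}{\sqrt2}.
\]
Let $u$ solve \eqref{eq:toads}, and set $\kappa=\frac52$ in case \textup{(C)} and $\kappa=2$ in case \textup{(F)}. There is $c\in\RR$ such that
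\begin{gather*}
X_\lambda(t)=\tfrac43t^{3/2}-\kappa\sqrt t\log t+\big(c+U^{-1}(\lambda)\big)\sqrt t+o(\sqrt t),\\
u\big(t,\ \tfrac43t^{3/2}-\kappa\sqrt t\log t+x\sqrt t,\ t+y\sqrt t\big)\longrightarrow U\big(x-c+y^2/2\big).
\end{gather*}
\end{corollary}

\subsection{Perspectives and further questions}
\paragraph{1. Type-dependent branching and jumps}
Our coupling uses a constant branching rate and continuous paths. Without these, the optimal trajectory need not spend its growth evenly in time. Polynomial corrections like those of \cite{MZ} may then appear.

\paragraph{2. Other growth regimes}
If $A$ varies slowly, the geodesic is almost horizontal. If $A$ grows exponentially, it turns within a bounded distance of its apex. Neither case is covered here.

\paragraph{3. Non-local competition}
When individuals of all types compete with each other, even the leading constant is smaller than $\frac43$ \cite{CHMTD}. Our results do not apply to that equation.

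\subsection{Organization of the paper}
Section~\ref{sec:spine} introduces the geodesic coordinates and the associated change of measure. Theorem~\ref{thm:ext} is proved in Section~\ref{sec:ext}, and Theorem~\ref{thm:FKPP} in Section~\ref{sec:FKPP}. The proofs of two geometric lemmas are given in Section~\ref{sec:geom}.

\section{Geodesic coordinates and the spine}\label{sec:spine}

\subsection{Preliminaries}
We extend $A$ and $u$ to even functions of $y$. We let $Y$ be a Brownian motion on $\RR$, so that the type is $|Y|$. Fix one of the three choices of $r_t$ and write $R=r_t$ and $h=h_t$. Then $2t=R+O(\log t)$ and $h\sim2t/k$.

From now on, \emph{abscissae are measured in units of $\sqrt{A(h)}$}, unless we speak of original units. We put $b=b_t/\sqrt{A(h)}$. A line of descent $S=(X,Y)$ is then a diffusion, of law $\PP_z$ when started from $z=(x,y)$, with generator
\[
L=a(y)\partial_x^2+\partial_y^2,\qquad a=A/A(h).
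\]
It is symmetric with respect to $\dd z=\dd x\,\dd y$. We write $\langle\nabla F,\nabla G\rangle=aF_xG_x+F_yG_y$.

All statements concern large $t$. The notation $F\lesssim G$ means $F\le CG$ with $C$ independent of $t$. A quantity is \emph{negligible} if it is $O(t^{-n})$ for every $n$. By (A) and Potter's bounds \cite{BGT}, $a(h\eta)\to|\eta|^\alpha$ locally uniformly on $\RR$, and with all derivatives away from $0$. Moreover,
\begin{equation}\label{eq:potter}
\int_{-y}^y|a'|\lesssim a(y),\qquad y|a'(y)|\lesssim a(y)\lesssim(y/h)^{\alpha/2}\qquad\text{for }\sqrt t\le y\le2h.
\end{equation}

After dividing lengths by $h$, the limiting metric is $\dd\chi^2/|\eta|^\alpha+\dd\eta^2$. The limiting geodesic is
\[
\Gamma=\Big\{(\chi,\eta):\ \chi=\int_0^\eta\frac{u^\alpha\,\dd u}{\sqrt{1-u^\alpha}},\ 0\le\eta\le1\Big\}.
\]
It has length $k$ and joins the origin to $(\bar b,1)$, where $\bar b=2k/(2+\alpha)$.

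\subsection{Geodesic coordinates}
We use the family of geodesics that cross the line $x=b$ at a right angle. The coordinate $\varphi$ is arc length along them, and $h+\psi$ is the height of the crossing.

\begin{lemma}\label{lem:coord}
There are an open neighbourhood $\cO$ of $\Gamma$ and functions $\varphi,\psi$ on $h\cO$, smooth off the axis $y=0$ and with Lipschitz first derivatives, which have the following properties.
\begin{enumerate}[label=(\roman*)]
\item $|\nabla\varphi|=1$, $\langle\nabla\varphi,\nabla\psi\rangle=0$ and $\varphi_x=a(h+\psi)^{-1/2}$. For $|y|\le h/2$ we have $\varphi_y=(1-a(y)/a(h+\psi))^{1/2}$. Both functions vanish at the origin. On the line $x=b$ we have $\varphi=R$ and $\psi=y-h$.
\item The maps $z\mapsto h^{-1}(\varphi,\psi)(hz)$ are injective. They converge in $C^1(\cO)$, and in $C^\infty$ locally off the axis, to a $C^1$-diffeomorphism that sends $\Gamma$ to $[0,k]\times\{0\}$. The second derivatives of $\varphi$ and $\psi$ are $O(h^{-1}+|a'(y)|)$.
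\item Let $\gamma(r)$ be the point where $(\varphi,\psi)=(r,0)$. Uniformly in $\tau\in[0,1]$,
\[
\frac12\int_0^{\tau R}L\varphi(\gamma(r))\,\dd r\to v(\tau),\qquad \frac2R\int_0^{\tau R}|\nabla\psi|^2(\gamma(r))\,\dd r\to\sigma_\tau^2 .
\]
The limits are continuous, $\sigma_\tau>0$ for $\tau>0$, $v(1)=-\frac12\log k$ and $\sigma_1=\sigma$.
\end{enumerate}
\end{lemma}

By (i) and (ii), near the two ends of the geodesic we have
\begin{align}
&\varphi=x+y+o(1)&&\text{if }|z|\le\log^3t,\label{eq:start}\\
&\varphi-R=(1+o(1))(x-b),\quad\psi=y-h+O(|x-b|)&&\text{if }|z-(b,h)|\lesssim t^{2/3}.\label{eq:end}
\end{align}
Fix a thin neighbourhood of $\Gamma$ with compact closure in $\cO$, and let $\Omega$ be its dilation by $h$. We take it so thin that, for each $K$, the parts of $\Omega$ where $x\le K$ and where $x\ge b-K$ lie in rectangles of $h\cO$ on which $\frac12\le\varphi_x\le2$. Then, on $\Omega$,
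\begin{equation}\label{eq:sides}
\varphi\le|y|+2x_+-\tfrac12x_-\ \text{ if }x\le K,\qquad \varphi\ge R-2K\ \text{ if }x\ge b-K .
\end{equation}
Let $\sT$ be the exit time of $S$ from $\Omega$. A star denotes reflection in the axis $y=0$, and $\Sigma_K=\{x\le K,\ |y|\le K\}$.

\begin{lemma}\label{lem:loc}
There are $c>0$ and a smaller neighbourhood of $\Gamma$, with dilation $\Omega'\subset\Omega$, such that the following hold for every $K$.
\begin{enumerate}[label=(\roman*)]
\item If $|z|\le K$, then $e^t\,\PP_z(X_t\ge b-K,\ S[0,t]\not\subset\Omega,\ S[0,t]\not\subset\Omega^*)\le e^{-ch}$.
\item If $z\in\Omega'$ and $s\le t$, then $e^s\,\PP_z(\sT\le s,\ S_s\in\Sigma_K)\le e^{2s-\varphi(z)-ch}$.
\item If $x\ge b-K$ and $z\notin\Omega'\cup\Omega'^*$, then $e^t\,\PP_z(S_t\in\Sigma_K)\le e^{-ch}$.
\end{enumerate}
\end{lemma}

Both lemmas are proved in Section~\ref{sec:geom}. We may assume that the closure of the smaller neighbourhood lies in the larger one.

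\subsection{Measure change along the geodesics}
Put $V_s=\int_0^sL\varphi(S_r)\,\dd r$ for $s\le\sT$. It\^o's formula applies to $\varphi$ and $\psi$, since their gradients are Lipschitz and $Y$ spends no time at $0$. As $|\nabla\varphi|=1$, the process $\varphi(S_s)-\varphi(z)-V_s$ is a stopped Brownian motion of variance $2$. Define $\QQ_z^\pm$, up to time $\sT$, by the densities
\begin{equation}\label{eq:girsanov}
\exp\big(\pm(\varphi(S_s)-\varphi(z)-V_s)-s\big)
\end{equation}
with respect to $\PP_z$. We call $S$ under $\QQ^+_z$ and $\QQ_z^-$ the forward and the backward spine. Its generator is $L\pm2\langle\nabla\varphi,\nabla\cdot\rangle$, so for $s\le\sT$
\begin{equation}\label{eq:sde}
\begin{aligned}
\varphi(S_s)&=\varphi(z)\pm2s+B_s+V_s,\\
\psi(S_s)&=\psi(z)+\int_0^s|\nabla\psi|(S_r)\,\dd B'_r+\int_0^sL\psi(S_r)\,\dd r .
\end{aligned}
\end{equation}
Here $B$ and $B'$, continued arbitrarily as Brownian motions after $\sT$, are \emph{independent} Brownian motions of variance $2$, because $\langle\nabla\varphi,\nabla\psi\rangle=0$.

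\begin{lemma}[The spine]\label{lem:spine}
\begin{enumerate}[label=(\roman*)]
\item Uniformly in $z\in\Omega$,
$\QQ^\pm_z\big[\exp\big(2\int_0^{\sT\wedge t}(|L\varphi|+|L\psi|)(S_r)\,\dd r\big)\big]\lesssim1$.
\item Let $\eps>0$. Write $\gamma_s=\gamma(2s)$ for the forward spine and $\gamma_s=\gamma(R-2s)$ for the backward spine. Suppose that $|z-\gamma_0|\lesssim t^{3/5}$. Outside an event of negligible $\QQ^\pm_z$-probability, for all $s\le t$ we have $|S_s-\gamma_s|\le t^{2/3}$ and
\[
\Big|V_s-\int_0^sL\varphi(\gamma_r)\,\dd r\Big|\le\eps,\qquad
\Big|\psi(S_s)-\psi(z)-\int_0^s|\nabla\psi|(\gamma_r)\,\dd B'_r\Big|\le\eps\sqrt t .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\delta_0>0$ such that $\varphi_y\ge\frac12$ on $\Omega\cap\{|y|\le2\delta_0h\}$. Let $\pi\ge0$ be a bounded function supported in $[-\delta_0h,\delta_0h]$ with $\int\pi\le\frac14$. We claim that
\begin{equation}\label{eq:khas}
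\QQ_z^\pm\Big[\exp\int_0^{\sT\wedge t}\pi(Y_r)\,\dd r\Big]\le2 .
\end{equation}
For the forward spine, let $F'(y)=\int_{-\infty}^ye^{y'-y}\pi(y')\,\dd y'$. The oscillation of $F$ is $\int\pi$, and
\[
F''+2\varphi_yF'=\pi+(2\varphi_y-1)F'\ge\pi-e^{-\delta_0h}.
\]
So the integral in \eqref{eq:khas} has expectation at most $\frac12$ from every starting point, and Khasminskii's lemma gives the claim. For the backward spine, reverse the direction of $y$.

By Lemma~\ref{lem:coord}, $|L\varphi|+|L\psi|\lesssim h^{-1}+|a'|$. Apply \eqref{eq:khas} to a multiple of $|a'|\ind{|y|\le\delta h}$, whose integral is small for small $\delta$ by \eqref{eq:potter}. Since $|a'|\lesssim1/h$ on the rest of $\Omega$, this proves (i).

We turn to (ii), discarding events of negligible probability as we go. By (i), the two drift integrals in \eqref{eq:sde} are at most $\log^2t$. The martingale terms have quadratic variation $O(t)$, so they are at most $t^{3/5}$. Thus $(\varphi,\psi)(S_s)$ stays within $O(t^{3/5})$ of $(\varphi,\psi)(\gamma_s)$ up to time $\sT\wedge t$. By Lemma~\ref{lem:coord}(ii), $\sT>t$ and $|S_s-\gamma_s|\le t^{2/3}$.

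Call a time \emph{low} if the height of $\gamma_s$ is at most $t^{3/4}$. The low times have total length $O(t^{3/4})$. By \eqref{eq:potter}, we may apply \eqref{eq:khas} to $t^{\alpha/10}|a'|\ind{|y|\le2t^{3/4}}$. Hence the low times contribute $o(1)$ to $V_s$. They also contribute $o(1)$ to $\int L\varphi(\gamma_r)\,\dd r$, since $\gamma$ crosses this region with vertical speed at least $\frac12$. At the other times, the ratio of $Y_s$ to the height of $\gamma_s$ tends to $1$. There $hL\varphi$ converges uniformly on $\{y\ge\delta h\}$ after rescaling, and is dominated by a multiple of $1+(y/h)^{\alpha/2-1}$. Dominated convergence gives the estimate for $V_s$.

Finally, $|\nabla\psi|$ is bounded, and its derivatives are $O(1/y)$ for $y\ge\sqrt t$. So the martingale $\int(|\nabla\psi|(S_r)-|\nabla\psi|(\gamma_r))\,\dd B'_r$ has quadratic variation $O(t^{3/4}+t^{5/6})$. The exponential martingale inequality gives the last estimate.
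\end{proof}

By (i) and the Cauchy--Schwarz inequality, a negligible event remains negligible after weighting by $e^{\pm V}$. We use this without further mention.

\section{Convergence of the extremal process}\label{sec:ext}
In this section $R=2t-\frac32\log t$.

\subsection{The two ends of a standard BBM}

\begin{lemma}\label{lem:twosided}
Let $(B_v)$ be a standard BBM. Then $\sum_{v\in\cN_s}(2s-|B_v(s)|)e^{|B_v(s)|-2s}$ converges almost surely to a limit $Z\in(0,\infty)$, and $\sum_{v\in\cN_t}\delta_{|B_v(t)|-R}\Rightarrow\cE(C_*Z)$ jointly with $Z$.
\end{lemma}

\begin{proof}
Particles with $B_v(s)\le0$ contribute $O(se^{-2s}\#\cN_s)$ to the derivative martingale of $B$, and this tends to $0$ almost surely. So $Z$ is the sum of the derivative martingale limits of $B$ and $-B$.

Let $\Phi(\lambda)=\bE[e^{-\lambda Z^+}]$ for a BBM started from $0$, and condition on the process up to time $\ell$. By \eqref{eq:BBM}, the probability that $v\in\cN_\ell$ has a descendant above $R-K$ at time $t$ tends to $1-\Phi(C_*e^{K+B_v(\ell)-2\ell})$. By \eqref{eq:tail}, the sum of these limits over $\{v:B_v(\ell)\le0\}$ tends to $0$ as $\ell\to\infty$. We may therefore keep only the upper extremes of the particles that are positive at time $\ell$, and only the lower extremes of the others.

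These subtrees are independent. For a test function $G\ge0$, write $e^{-\lambda C(G)}$ for the Laplace functional of $\cE(C_*\lambda)$. The conditional Laplace functional of the retained extremes tends, as $t\to\infty$, to
\[
\prod_{v\in\cN_\ell}\Phi\big(C(G)e^{|B_v(\ell)|-2\ell}\big).
\]
Since $\min_v(2\ell-|B_v(\ell)|)\to\infty$, \eqref{eq:tail} shows that this product tends almost surely to $e^{-C(G)Z}$ as $\ell\to\infty$.
\end{proof}

\subsection{Coupling with a standard BBM}
Let $s_0=\log^2t$. We attach to each particle two further coordinates $B_v$ and $B'_v$.
\begin{itemize}
\item Up to time $s_0$, we set $B=Y$ and $\dd B'=\dd X/\sqrt{a(Y)}$.
\item After time $s_0$, suppose that the ancestor at time $s_0$ has $Y>0$. Then $\dd B$ and $\dd B'$ are the martingale parts of $\dd\varphi(S)$ and $\dd\psi(S)/|\nabla\psi|$. If the line of descent leaves $\Omega$, we return to the first rule for good.
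\item If the ancestor at time $s_0$ has $Y\le0$, we apply the second rule to the reflected path and change the sign of $\dd B$.
\end{itemize}
In each case $(\dd B,\dd B')$ is a predictable orthogonal transformation of the driving planar Brownian motion. The branching times do not depend on the motion. By L\'evy's characterisation, $(B_v)$ is therefore a standard BBM. Given the tree and $(B_v)$, the process $(B'_v)$ is a Brownian motion of variance $2$ along every line of descent.

Fix $\eps>0$. A line of descent is \emph{upper typical} if $Y_{s_0}\in[s_0,3s_0]$, $|X_{s_0}|\le t^{-\alpha/4}$, and the path after $s_0$ satisfies the three estimates of Lemma~\ref{lem:spine}(ii) for the forward spine during $[0,t-s_0]$. \emph{Lower typical} is the mirror notion.

\begin{lemma}\label{lem:typical}
Let $K>0$. With probability tending to $1$, every $v\in\cN_t$ such that $|B_v(t)|\ge R-K$ or $X_v(t)\ge b-K$ is upper or lower typical.
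\end{lemma}

\begin{proof}
By the many-to-one formula, the expected number of particles with a given path property is $e^t$ times its probability for one line of descent.

Consider first the particles with $B_v(t)\ge R-K$. Tilt the line of descent by $e^{B_t-B_0-t}$. The expected number of these particles that are not upper typical is at most a constant times $e^{2t-R}=t^{3/2}$ times the tilted probability of not being upper typical. Under the tilt, $Y$ has drift $2$ up to time $s_0$, and $a(Y)\le t^{-\alpha+o(1)}$ as long as $|Y|\le4s_0$. So the conditions at time $s_0$ fail with negligible probability. Afterwards the path is a forward spine, and Lemma~\ref{lem:spine} applies. The case $B_v(t)\le-R+K$ is symmetric.

Consider now the particles with $X_v(t)\ge b-K$. By Lemma~\ref{lem:loc}(i) and symmetry, we may assume that the path stays in $\Omega$. Then $\varphi(S_t)\ge R-2K$ by \eqref{eq:sides}. By \eqref{eq:girsanov}, the expected number of these particles that are not upper typical is at most a constant times
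\[
t^{3/2}\,\QQ_z^+\big[e^{V_t};\ \sT>t,\ \text{not upper typical}\big],
\]
where $z$ is the initial point. As long as $|z'|\le\log^3t$, the drift of the forward spine at $z'$ is $(t^{-\alpha+o(1)},\,2+o(1))$. So the conditions at time $s_0$ again fail with negligible probability. The Markov property and Lemma~\ref{lem:spine} finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ext}}
For an upper typical particle, \eqref{eq:start} gives $\varphi(S_{s_0})=B_{s_0}+o(1)$. By Lemma~\ref{lem:coord}(iii),
\[
\big|\varphi(S_t)-B_t+\tfrac12\log k\big|\le2\eps .
\]
The point $S_t$ is within $O(t^{2/3})$ of $(b,h)$, so \eqref{eq:end} applies. Recall also that $\max_v|B_v(t)|-R$ is tight. Hence, with probability tending to $1$, all the particles of Lemma~\ref{lem:typical} satisfy
\begin{equation}\label{eq:match}
\Big|X_v(t)-b-\big(|B_v(t)|-R-\tfrac12\log k\big)\Big|\le3\eps .
\end{equation}
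As $K$ and $\eps$ are arbitrary, Lemma~\ref{lem:twosided} shows that $\sum_v\delta_{X_v(t)-b}$ converges to $\cE(C_*Z)$ translated by $-\frac12\log k$. This is $\cE(C_*Z/\sqrt k)$. The BBM $(B_v)$ depends on $t$, but its law does not, and it equals $(Y_v)$ up to time $s_0\to\infty$. So the convergence is joint with the variable $Z$ of the theorem.

The limit has no multiple points. By \eqref{eq:match}, the rightmost particle is therefore, with probability tending to $1$, the particle that maximises $|B_v(t)|$. This particle is determined by the tree and $(B_v)$. By typicality and \eqref{eq:end}, its type differs from
\[
h+\int_0^{t-s_0}|\nabla\psi|(\gamma(2r))\,\dd B'_{s_0+r}
\]
by at most $2\eps\sqrt t$. The integral is independent of the tree and of $(B_v)$. It is centred Gaussian, with variance $(\sigma^2+o(1))t$ by Lemma~\ref{lem:coord}(iii). \qed

\section{The FKPP equation and the travelling wave}\label{sec:FKPP}
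Set $N=A(t)^{-1/2}$ in case (C) and $N=1$ in case (F). Put $\rho=N/t^2$, so that $R=2t+\log\rho$. On $\Omega$ define
\[
\xi=\varphi(z)-2s,\qquad w(s,z)=e^{\xi}u(s,z),\qquad q(s,z)=1-\frac{f(u(s,z))}{u(s,z)}.
\]
We call $\xi$ the \emph{lead} of the point $(s,z)$. The assumptions on $f$ give $0\le q\le1$ and $q\lesssim u$.

We first find $w$ at leads of order $\sqrt t$, using the forward spine. We then pass to smaller leads, using the backward spine. Finally we compare $u$ with the travelling wave.

\subsection{Feynman--Kac representations}
We have $\partial_su=Lu+(1-q)u$. By the Feynman--Kac formula and \eqref{eq:girsanov}, for every stopping time $r\le s\wedge\sT$,
\begin{equation}\label{eq:back}
w(s,z)=\QQ^-_z\Big[\exp\Big(-V_r-\int_0^rq(s-r',S_{r'})\,\dd r'\Big)\,w(s-r,S_r)\Big].
\end{equation}
Let $\omega(s,z)$ be the right-hand side with $r=s$, restricted to $\{\sT>s\}$. By \eqref{eq:sides}, $w(0,\cdot)\lesssim1$. So $\omega\lesssim1$ by Lemma~\ref{lem:spine}(i). Together with Lemma~\ref{lem:loc}(ii), this gives
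\begin{equation}\label{eq:crude}
0\le w-\omega\le e^{-ch},\qquad w\lesssim1,\qquad q\lesssim e^{-\xi}\qquad\text{on }[0,t]\times\Omega'.
\end{equation}

The diffusion killed on leaving $\Omega$ is symmetric, so $\omega$ can also be read forwards. Define
\[
\bQ=\frac1N\int_\Omega w(0,z)\,\QQ^+_z\,\dd z,\qquad W_s=\ind{\sT>s}\exp\Big(V_s-\int_0^sq(r,S_r)\,\dd r\Big).
\]
Time reversal and \eqref{eq:girsanov} give, for measurable $G\ge0$,
\begin{equation}\label{eq:forw}
\frac1N\int_\Omega G(z)\,\omega(s,z)\,\dd z=\bQ[W_s\,G(S_s)].
\end{equation}

The measure $\bQ$ has bounded mass. In case (C) this holds because the support of $u_0$ has width $O(N)$ in our units, and in case (F) it follows from \eqref{eq:sides}. Write $\xi_s=\varphi(S_s)-2s$, so that $\xi_s=\xi_0+B_s+V_s$ and $\xi_0\le C$.

Fix $\eps\in(0,1)$. Let $\cG$ be the event that $|S_0|\le t^{1/4}$ and that the estimates of Lemma~\ref{lem:spine}(ii) hold. Its complement is negligible under $\bQ$. On $\cG$ the spine stays in $\Omega'$, and $|V_s|\le C_0$ for a constant $C_0$ that does not depend on $\eps$.

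\subsection{The diffusive scale}
We use the following ballot inequality for the random walk $(B_j)_{j\ge0}$; see \cite[Section 3]{Mal2}. For each $K>0$ there is $C$ such that, for all $x\ge0$ and $n\ge1$,
\begin{equation}\label{eq:ballot}
\PP\big(B_j\ge-x-K\log(1+j)\text{ for }1\le j\le n\big)\le C(1+x)\,n^{-1/2}.
\end{equation}
Let $\mathcal R_\tau$ have density $(2\tau)^{-1}xe^{-x^2/4\tau}$ on $(0,\infty)$, and let $\mathcal Z$ be an independent standard Gaussian variable.

\begin{proposition}\label{prop:weak}
We have $\bQ[W_s]\lesssim s^{-1/2}$ for $1\le s\le t$. There is $M\in(0,\infty)$ such that, for every $\tau\in(0,1)$ and every bounded Lipschitz function $G$,
\[
\sqrt t\;\bQ\Big[W_{\tau t}\,G\Big(\frac{\xi_{\tau t}}{\sqrt t},\frac{\psi(S_{\tau t})}{\sqrt t}\Big)\Big]\longrightarrow M\Lambda_\tau(G),\qquad
\Lambda_\tau(G)=\frac{e^{v(\tau)}}{\sqrt{\pi\tau}}\,\EE\big[G(\mathcal R_\tau,\sigma_\tau\mathcal Z)\big].
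\]
\end{proposition}

\begin{proof}
\emph{Step 1: the mass behind a logarithmic barrier.}
For integers $n\ge1$ we have $u(n,z)\le e^n\PP_z(S_n\in\operatorname{supp}u_0)$. Given $Y$, the variable $X_n$ is Gaussian, and $A$ grows at most polynomially. So there are $c,C>0$ such that, in original units,
\[
u(n,x,y)\lesssim\exp\big(-(x_++|y|)^c\big)\qquad\text{whenever }x_++|y|\ge Cn^C.
\]
In case (C) this also holds with $|x|$ in place of $x_+$. We combine this with $u\le1$, and in case (F) with \eqref{eq:sides} for $x\le0$. The result is
\[
\int_\Omega\min(1,e^{\xi/2})\,u(n,z)\,\dd z\lesssim Nn^{C'}
\]
for some $C'$. Since $\omega\le e^\xi u$, \eqref{eq:forw} allows us to fix $K$ so large that
\begin{equation}\label{eq:behind}
\bQ\big[W_n;\ \xi_n<-K\log(1+n)\big]\lesssim n^{-3},\qquad1\le n\le t .
\end{equation}

\emph{Step 2: the last visit behind the barrier.}
For an integer $\ell\ge1$ and $s\in[\ell,t]$, let $\mathcal B_{\ell,s}$ be the event that $\xi_n\ge-K\log(1+n)$ for all integers $n\in[\ell,s]$. Decompose its complement according to the last $n$ at which the inequality fails. On $\cG$ we have $W_s\lesssim W_n$, and the increments of $B$ after time $n$ must satisfy the event in \eqref{eq:ballot} with $x=O(\log(1+n))$. Hence
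\begin{equation}\label{eq:last}
\bQ\big[W_s;\ \cG\setminus\mathcal B_{\ell,s}\big]\lesssim\sum_{\ell\le n\le s}\frac{\log(1+n)}{n^3\sqrt{1+s-n}}\lesssim\frac1{\ell\sqrt s}.
\end{equation}
Also $\bQ[W_s;\cG\cap\mathcal B_{1,s}]\lesssim s^{-1/2}$ by \eqref{eq:ballot}. This proves the first assertion.

\emph{Step 3: fixed times.}
We show that $M(\ell)=\lim_{t\to\infty}\bQ[W_\ell\,(\xi_\ell)_+]$ exists for each $\ell$. For continuous $H$ of at most linear growth, \eqref{eq:girsanov} gives
\[
\bQ[W_\ell H(\xi_\ell)]=\frac1N\int_\Omega u_0(z)\,\EE_z\Big[e^{\xi_\ell}H(\xi_\ell)\,e^{\int_0^\ell(1-q(r,S_r))\dd r};\ \sT>\ell\Big]\dd z .
\]
In original units, neither $u$ nor the diffusion depends on $t$.

In case (C), we integrate in original units. Then $N^{-1}\dd z$ converges to a multiple of Lebesgue measure, and $\varphi(S_\ell)\to Y_\ell$ by \eqref{eq:start}.

In case (F), only $x<0$ contributes in the limit. For fixed $x<0$ the original abscissa tends to $-\infty$. Thus $u_0\to g$ and $\varphi(S_\ell)\to x+Y_\ell$. Moreover $u(r,S_r)\to\bar u(r,Y_r)$, where $\bar u$ is the solution with datum $g$, because $|u-\bar u|(r,z)\le e^r\EE_z[|u_0-g|(S_r)]$.

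In both cases the exponential moments of $\varphi(S_{\ell\wedge\sT})-\varphi(z)$ are bounded. With \eqref{eq:sides}, this justifies passing to the limit. The limit is positive for $H(x)=(x-C)_+$, whatever $C$ is.

\emph{Step 4: from time $\ell$ to time $s=\tau t$.}
Let $\ell\ge2$, condition on the path up to time $\ell$, and put $x=\xi_\ell$. Let $E$ be the event that $x+B_r-B_\ell>2C_0$ for all $r\in[\ell,s]$. On $\cG$ it implies $\mathcal B_{\ell,s}$. We need three conditional estimates, whose constants do not depend on $\ell$.

First, let $\vartheta$ be the time that $x+B_{\ell+\cdot}-B_\ell$ takes to reach $(-\infty,2C_0]$. On $(0,\infty)$ it has density $O(x_+r^{-3/2})$. Applying \eqref{eq:ballot} from the next integer time, we get
\begin{equation}\label{eq:e1}
\begin{aligned}
\PP\big(\cG\cap\mathcal B_{\ell,s}\setminus E\big)&\lesssim\EE\Big[\frac{\log(\ell+\vartheta)}{\sqrt{1+s-\ell-\vartheta}};\ \vartheta\le s-\ell\Big]\\
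&\lesssim\frac{\log(\ell+x_+)}{\sqrt t}+\frac{x_+\log t}t .
\end{aligned}
\end{equation}

Second, the Dirichlet heat kernel of the half-line satisfies $\int_0^\infty p_r(x,y)\,\dd r\le y$ and $p_r(x,y)\lesssim xyr^{-3/2}$. The probability of staying positive for a time $r$, starting from $y$, is $O(y/\sqrt r)$. We use $q\lesssim e^{-\xi}$ and split the time integral in the middle. This yields
\begin{equation}\label{eq:e2}
\EE\Big[\int_\ell^sq(r,S_r)\,\dd r;\ \cG\cap E\Big]\lesssim\frac1{\sqrt t}+\frac{x_+}t .
\end{equation}

Third, by the reflection principle, $\sqrt{\pi s}\,\PP(E)$ is $O(x_+)$ and converges to $(x-2C_0)_+$. Given $E$, the variable $(B_s-B_\ell)/\sqrt t$ converges in law to $\mathcal R_\tau$. Both limits are locally uniform in $x$. The process $B'$ is independent of $B$. On $\cG$, the quantities $V_s-V_\ell$ and $\psi(S_s)/\sqrt t$ are within $3\eps$ of $v(\tau)$ and $t^{-1/2}\int_0^s|\nabla\psi|(\gamma_r)\,\dd B'_r$ respectively.

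We now integrate these estimates against $W_\ell\,\dd\bQ$. We have $\bQ[W_\ell(\xi_\ell)_+^2]\lesssim\ell$ and $\bQ[W_\ell]\lesssim\ell^{-1/2}$, and also $\log(\ell+x_+)\le\log\ell+x_+/\ell$. Let $I_t(G)$ denote the left-hand side in the proposition. Adding \eqref{eq:last} and letting $\eps\downarrow0$, we obtain
\[
\limsup_{t\to\infty}\big|I_t(G)-M(\ell)\Lambda_\tau(G)\big|\lesssim\frac{\log\ell}{\sqrt\ell}.
\]
With $G=1$, this shows that $M(\ell)$ is a Cauchy sequence. Its limit $M$ satisfies the stated convergence.

Finally, take $\ell=2$ and keep only the event $E$. The second and third estimates give $\liminf_tI_t(1)\gtrsim\lim_t\bQ[W_2(\xi_2-C)_+]$ for some $C$. This is positive by Step 3, so $M>0$.
\end{proof}

Let $\cU_t(x,y)$ be the value of $t^{3/2}N^{-1}w$ at time $t/2$, at the point where $\xi=x\sqrt t$ and $\psi=y\sqrt t$. We consider it on the range $|\xi|+|\psi|\lesssim t^{2/3}$.

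\begin{corollary}\label{cor:point}
The functions $\cU_t$ are uniformly bounded. For some $c_1>0$ and every $\delta>0$,
\[
\cU_t(x,y)\longrightarrow c_1\,x\,e^{-x^2/2}\,e^{-y^2/2\sigma_{1/2}^2}\qquad\text{uniformly for }\delta\le x\le1/\delta\text{ and all }y.
\]
Moreover, $w(t,z)$ is negligible, uniformly over $z\in\Omega'$ with $|\xi|\le t^{2/3}$ and $|\psi|\ge t^{3/5}$.
\end{corollary}

\begin{proof}
By \eqref{eq:crude} we may replace $w$ by $\omega$. In the coordinates $(s,\xi,\psi)$, this function solves
\[
\partial_s\omega=\partial_\xi^2\omega+|\nabla\psi|^2\partial_\psi^2\omega+L\varphi\,\partial_\xi\omega+L\psi\,\partial_\psi\omega-(L\varphi+q)\,\omega .
\]
For $s\in[t/4,t]$ and $|\xi|\lesssim t^{2/3}$, the height $y$ is comparable to $h$. There $|\nabla\psi|$ is bounded above and below, and $L\varphi$ and $L\psi$ are $O(1/t)$. After the scaling $(s/t,\xi/\sqrt t,\psi/\sqrt t)$, the equation is therefore uniformly parabolic, with bounded coefficients apart from $tq\ge0$.

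Dropping $q$ makes $\omega$ a nonnegative subsolution. By the local maximum principle \cite{Lie}, its value at a point is at most a constant times its average over a backward cylinder. The mass bound in Proposition~\ref{prop:weak} then shows that $\cU_t$ is bounded. The convergence for $\tau\in[\frac14,\frac12]$ shows in the same way that $\limsup_t\sup_{|y|\ge y_1}\cU_t\to0$ as $y_1\to\infty$.

Where $\xi\ge\delta\sqrt t$ we have $tq\to0$ by \eqref{eq:crude}. So interior H\"older estimates \cite{Lie} make $\cU_t$ locally equicontinuous on $\{x>0\}$. The Jacobian of $(\xi,\psi)$ is asymptotically constant on the scale $\sqrt t$. Hence \eqref{eq:forw} and Proposition~\ref{prop:weak} with $\tau=\frac12$ identify the limit.

Lastly, by Lemma~\ref{lem:spine}, the mass of $\omega(s,\cdot)$ in $\{|\psi|\ge t^{3/5}/2\}$ is negligible for $s\le t$. The local maximum principle on unscaled cylinders of unit size gives the last assertion.
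\end{proof}

\subsection{The tail of the front}
Write $\fg(y)=e^{-y^2/2\sigma^2}$ and $t'=t-\sqrt t$.

\begin{proposition}\label{prop:slope}
There is $c_2>0$ such that, uniformly over points with $|\xi|\le t^{2/5}$ and $|\psi|\le2t^{3/5}$ at time $t'$,
\[
\rho^{-1}w(t',z)=\big(c_2\,\fg(\psi/\sqrt t)+o(1)\big)\,\xi_++O(\log t).
\]
\end{proposition}

\begin{proof}
Choose $K\ge2$ with $t^{-K}\le\rho$. Since $w\le e^\xi$, we may assume that $\xi\ge-K\log t$. Run the backward spine from $z$ for the time $s=t'-t/2$. Its lead at time $r$ is $\xi+B_r+V_r$, and $V_r=O(1)$ as long as it stays near $\gamma$. We stop it if it leaves $\Omega'$. By Lemma~\ref{lem:spine} and \eqref{eq:crude}, the exceptional event of that lemma contributes a negligible amount to \eqref{eq:back}.

Let $E^\pm$ be the event that $\xi+B_r>\mp K\log t$ for all $r\le s$. For an upper bound, stop when $E^+$ fails, at which point $w\lesssim t^{-K}$, and use $q\ge0$. For a lower bound, keep only $E^-$, on which $q\lesssim t^{-K}$. We obtain
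\[
(1-o(1))\,J^--O(\rho)\le w(t',z)\le J^++O(\rho),\qquad J^\pm=\QQ_z^-\big[e^{-V_s}w(t/2,S_s);\ E^\pm,\ \sT>s\big].
\]

The distance $d^\pm=(\xi\pm K\log t)_+$ to the barrier is $o(\sqrt t)$. By the reflection principle, $E^\pm$ has probability $(1+o(1))\,d^\pm/\sqrt{\pi s}$. Given $E^\pm$, the final lead divided by $\sqrt t$ converges in law to $\mathcal R_{1/2}$. Up to the errors in Lemma~\ref{lem:spine}(ii), $V_s$ equals $v(1)-v(\frac12)$, and the increment of $\psi/\sqrt t$ is a centred Gaussian variable of variance $\sigma^2-\sigma_{1/2}^2$, independent of $B$.

Now insert Corollary~\ref{cor:point} and let $\eps\downarrow0$. The convolution of the two Gaussian densities is a multiple of $\fg$. Hence $J^\pm=\rho\,d^\pm\big(c_2\fg(\psi/\sqrt t)+o(1)\big)$, up to a negligible term, for some $c_2>0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:FKPP}}
Let $\zeta=\xi-\log\rho$, so that $\zeta=\varphi-R$ at time $t$. Fix $K$ and $\eps>0$. Take a point $z$ with
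\begin{equation}\label{eq:range}
-2K\le\varphi(z)-R\le t^{1/4},\qquad|\psi(z)|\le t^{3/5}.
\end{equation}
Set $\Theta=c_2\fg(\psi(z)/\sqrt t)+\eps$ and $\tilde u=U(\zeta-\log\Theta)$. Because $|\nabla\varphi|=1$,
\[
(\partial_s-L)\tilde u=f(\tilde u)-L\varphi\;U'(\zeta-\log\Theta).
\]
We work for $s\in[t',t]$ in the box $|\zeta|\le t^{1/3}$, $|\psi-\psi(z)|\le t^{1/3}$. There $L\varphi=O(1/t)$. Since $f'\le1$, the difference $D=u-\tilde u$ satisfies
\[
(\partial_s-L)D=\tilde q\,D+O\big(t^{-2/3}e^{-\zeta}\big),\qquad\text{with }\tilde q\le1 .
\]
We apply the Feynman--Kac formula and \eqref{eq:girsanov}, as in \eqref{eq:back}. The backward spine leaves the box within time $\sqrt t$ with negligible probability, and $e^\zeta|D|$ is polynomially bounded in the box. Therefore
\begin{equation}\label{eq:diff}
(e^\zeta D_+)(t,z)\lesssim\QQ^-_z\big[(e^\zeta D_+)(t',S_{\sqrt t});\ \text{the spine stays in the box}\big]+t^{-1/6}.
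\end{equation}

Consider the box at time $t'$. Where $\zeta\ge\log^2t$, Proposition~\ref{prop:slope} gives $e^\zeta u=(\Theta-\eps+o(1))\zeta$, whereas $e^\zeta\tilde u=(\Theta+o(1))\zeta$. So $D_+=0$ there. Where $\zeta\le\log^2t$, the same proposition gives $e^\zeta(u+\tilde u)\lesssim\min(e^\zeta,\log^2t)$. Along the spine, the final value of $\zeta$ is within $o(1)$ of a Gaussian variable of variance $2\sqrt t$. Hence the expectation in \eqref{eq:diff} is $O(t^{-1/4}\log^4t)$. Uniformly over \eqref{eq:range}, we conclude that
\begin{equation}\label{eq:upper}
u(t,z)\le U\big(\varphi(z)-R-\log(c_2\fg(\psi(z)/\sqrt t)+\eps)\big)+o(1).
\end{equation}
If $\psi(z)/\sqrt t$ stays bounded and $\eps$ is small, the same argument applies to $\tilde u-u$ with $\eps$ replaced by $-\eps$. It gives the matching lower bound. Letting $\eps\downarrow0$ and using \eqref{eq:end}, we obtain the first assertion of the theorem, with $x_\infty=\log c_2$.

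It remains to locate $X_\lambda(t)$. The lower bound follows from the first assertion at $y=0$. For the upper bound, consider any point $z$ with $x\ge b-K$. If $z\notin\Omega'\cup\Omega'^*$, then $u(t,z)\le e^{-ch}$ by Lemma~\ref{lem:loc}(iii). By symmetry we may thus assume that $z\in\Omega'$, so that $\varphi-R\ge-2K$. If $\varphi-R>t^{1/4}$, then $u(t,z)$ is negligible by \eqref{eq:crude}. If not, but $|\psi|>t^{3/5}$, it is negligible by Corollary~\ref{cor:point}. In the remaining case \eqref{eq:upper} and \eqref{eq:end} apply. Thus, for every $x'\in\RR$,
\[
\limsup_{t\to\infty}\ \sup\{u(t,x,y):x\ge b+x',\ y\in\RR\}\le U(x'-x_\infty).
\]
Since $U$ is strictly decreasing, the proof is complete. \qed

\section{Proofs of the geometric lemmas}\label{sec:geom}
In this section all lengths are divided by $h$. The coordinates are $(\chi,\eta)$, and $a_h(\eta)=a(h\eta)$.

\subsection{Proof of Lemma \ref{lem:coord}}
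For $H$ near $1$, put $p=a_h(H)^{-1/2}$. Consider the geodesic
\[
\dot\chi=p\,a_h(\eta),\qquad\ddot\eta=-\tfrac12p^2a_h'(\eta),
\]
which at time $R/h$ passes through $(b/h,H)$ with $\dot\eta=0$. It satisfies $\dot\eta^2=1-p^2a_h(\eta)$. So on its ascending part, continued slightly below the axis,
\[
\chi=\frac bh-\Xi(H,\eta),\qquad\Xi(H,\eta)=\int_\eta^H\frac{p\,a_h}{\sqrt{1-p^2a_h}}.
\]
By \eqref{eq:Rb}, the geodesic with $H=1$ passes through the origin at time $0$. Let $F_h$ map $(\text{time},H-1)$ to the corresponding point. We shall define $(\varphi,\psi)/h$ as its inverse.

Where $\eta\ge\frac14$, the coefficients of the differential equation converge in $C^\infty$, and hence so does $F_h$. Where $\eta\le\frac12$, we use $\eta$ as the parameter. The abscissa and the time are then their values at $\eta=\frac12$, minus integrals over $[\eta,\frac12]$ of smooth functions of $(p,a_h)$. It follows that $F_h$ converges in $C^1$, that it converges in $C^\infty$ locally off the axis, and that its second derivatives are $O(1+|a_h'(\eta)|)$.

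The Jacobian $J$ of $F_h$ equals $\dot\eta\,\partial_H\Xi$ on the ascending part, and it equals $1$ at the apex of the central geodesic. In the limit, $\Xi(H,\eta)=H^{1+\alpha/2}I(\eta/H)$ with $I(\eta)=\int_\eta^1|u|^\alpha(1-|u|^\alpha)^{-1/2}\dd u$. Along $\Gamma$, the limiting Jacobian is therefore
\[
\Big(1+\frac\alpha2\Big)I(\eta)\sqrt{1-\eta^\alpha}+\eta^{1+\alpha}>0 .
\]
Integrating the derivative of $u\sqrt{1-u^\alpha}$ over $[0,1]$ gives $(1+\frac\alpha2)I(0)=k$. So the limiting Jacobian equals $k$ at the origin.

Since $\Gamma$ is an embedded compact arc, the limit of $F_h$ is a diffeomorphism near $[0,k]\times\{0\}$. By the $C^1$ convergence, so is $F_h$, on a smaller neighbourhood. This defines $\varphi$ and $\psi$ and proves (ii).

The geodesics have unit speed and cross the line $\chi=b/h$ orthogonally. By the method of characteristics, $(\varphi_x,\varphi_y)=(p,\dot\eta)$. The function $\psi$ is constant along each geodesic. This proves (i).

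We now return to the units of Section~\ref{sec:spine}. The vector field $(a\varphi_x,\varphi_y)$ generates the flow along the geodesics, and its divergence is $L\varphi$. By Liouville's formula, $L\varphi(\gamma(r))=\frac{\dd}{\dd r}\log J$. So the first limit in (iii) exists, and $v(1)=\frac12\log(1/k)$.

The second limit exists by the $C^1$ convergence, and it is positive because $|\nabla\psi|^2=a/J^2$. To compute $\sigma_1$, differentiate $\langle\nabla\varphi,\nabla\psi\rangle=0$ with respect to $x$ and use $\varphi_x=a(h+\psi)^{-1/2}$. This gives
\[
\frac{\dd}{\dd r}\psi_x(\gamma(r))=\frac{a'(h)}2\,|\nabla\psi|^2(\gamma(r)),\qquad\text{where }a'(h)\sim\frac\alpha h .
\]
At the apex $\psi_x=0$, and at the origin $\psi_x=-1/\partial_H\Xi\to-1/k$. Hence $\int_0^R|\nabla\psi|^2(\gamma(r))\,\dd r\sim2h/(\alpha k)$. As $R\sim kh$, we get $\sigma_1^2=4/(\alpha k^2)$. \qed

\subsection{Proof of Lemma \ref{lem:loc}}
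Write $|\dot z|^2=\dot\chi^2/|\eta|^\alpha+\dot\eta^2$, with $0/0=0$, and let $\Sigma=\{\chi\le0,\ \eta=0\}$.

\paragraph{Shortest paths}
We claim that every path from $\Sigma$ to $\{\chi\ge\bar b\}$ has length at least $k$, with equality only for $\Gamma$ and $\Gamma^*$.

Along $\Gamma$, the ratio $(\bar b-\chi)/\eta^{1+\alpha/2}$ decreases from $\infty$ to $0$. So the images of $\Gamma$ under the dilations $(\bar b-\chi,\eta)\mapsto(\lambda^{1+\alpha/2}(\bar b-\chi),\lambda\eta)$ foliate the quadrant $\{\chi\le\bar b,\ \eta\ge0\}$ minus its corner. Let $\Delta(\chi,\eta)$ be the remaining length of the leaf through $(\chi,|\eta|)$. By the previous proof and scaling, $\Delta$ is $C^1$ on the quadrant away from the corner, with gradient of length one. It is continuous and vanishes on $\chi=\bar b$. On $\Sigma$ we have $\Delta\ge k$, with equality only at the origin. Along any path, $-\dot\Delta\le|\dot z|$ almost everywhere, with equality only while the path follows a leaf towards the line. This proves the claim.

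Paths of bounded length starting in a bounded set form a compact family after reparametrisation, and length is lower semicontinuous. We denote the rescaled neighbourhoods by $\Omega$ and $\Omega'$ again, and let $\bar\varphi$ be the limit of the rescaled $\varphi$. The claim then yields $\Omega'$ and $c>0$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item A path from the origin to $\{\chi\ge\bar b\}$ that is contained neither in $\Omega$ nor in $\Omega^*$ has length at least $k+2c$.
\item A path from a point $z\in\overline{\Omega'}$ to $\Sigma$ that leaves $\Omega$ has length at least $\bar\varphi(z)+2c$.
\item A path to $\Sigma$ from a point of $\{\chi\ge\bar b\}$ outside $\Omega'\cup\Omega'^*$ has length at least $k+2c$.
\end{enumerate}
Only (b) needs comment. If it failed for every choice of $\Omega'$ and $c$, we would obtain in the limit a path from a point $z\in\Gamma$ to $\Sigma$ that leaves $\Omega$ and has length at most $\bar\varphi(z)$. Reversing it and appending the rest of $\Gamma$ would contradict the claim. Having chosen $\Omega'$, we decrease $c$ if necessary to obtain (a) and (c).

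\paragraph{Large deviations}
We can write $X_s=X_0+\widetilde B(\int_0^sa(Y_r)\,\dd r)$, where $\widetilde B$ is a Brownian motion of variance $2$ independent of $Y$. After rescaling, these maps of $(Y,\widetilde B)$ converge uniformly on compact sets to a continuous map. We apply Schilder's theorem and the contraction principle. Whenever $S_0/h$ converges, the path $\tau\mapsto S_{h\tau}/h$ satisfies a large deviation principle with speed $h$ and good rate function $\frac14\int|\dot z|^2$. Since $\frac14|\dot z|^2\ge|\dot z|-1$, every closed set $\mathcal S$ of paths on $[0,\tau]$ has probability at most
\begin{equation}\label{eq:LDP}
\exp\Big(h\big(\tau-\inf_{\mathcal S}\text{length}+o(1)\big)\Big).
\end{equation}

To obtain the uniform statements of the lemma, we argue along subsequences on which the rescaled starting point and time horizon converge. We enlarge the horizon and the target set slightly, which by compactness changes the bounds in (a)--(c) by an arbitrarily small amount. Since $2t=kh+o(h)$, \eqref{eq:LDP} with (a) gives (i), and with (b) gives (ii).

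In the same way, (c) gives (iii) when $z/h$ stays bounded. If $|y|\ge Ch$ with $C$ large, then (iii) follows from the Gaussian tail of $Y$. Finally, $\PP_z(S_t\in\Sigma_K)$ is nonincreasing in $x$, which covers $x\ge b+h$. \qed

\end{document}
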